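\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
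\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Cantor spectrum on $\Z^2$]{Cantor spectrum for rapidly approximated
 limit-periodic Schr\"odinger operators on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
 Limit-periodic potentials on $\Z^2$ that are approximated by periodic ones
 faster than any power of the period are studied. It is shown that a generic
 potential in this class has Cantor spectrum. The reason is that any energy
 can be removed from the spectrum of a periodic operator by a perturbation
 that is smaller than a prescribed negative power of its own period.
 In particular, no polynomial rate of approximation implies
 the discrete Bethe--Sommerfeld property.
\end{abstract}

\maketitle

\section{Introduction}

The goal of this paper is to show that in dimension two, just as in
dimension one, Cantor spectrum is typical even for limit-periodic potentials
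that are very close to periodic ones. Fix integers $p,q\geq 2$ and consider
$\Delta+V$ on $\ell^2(\Z^2)$, where
\begin{equation}\label{eq:class}
 V=\sum_{t=1}^{\infty}V_t,\qquad V_t\text{ is $(p^t,q^t)$-periodic},\qquad
 \lim_{t\to\infty}\|V_t\|_\infty^{1/t}=0.
\end{equation}
These potentials form a Fr\'echet space $\cS$, the limit-periodic counterpart
of the space of $C^\infty$ sampling functions. The results are the following.
\begin{enumerate}
 \item[(i)] Theorem~\ref{thm:gap} removes any given energy from the spectrum
  of any $(p^t,q^t)$-periodic operator, by a periodic perturbation that is
  arbitrarily small in $\cS$.
 \item[(ii)] Theorem~\ref{thm:cantor} shows that for generic $V\in\cS$ the
  spectrum is a Cantor set, near no point of which the integrated density of
  states is H\"older continuous.
 \item[(iii)] Corollary~\ref{cor:rate} shows that no condition of the form
  $\|V_t\|_\infty\leq\eps A^{-t}$ forces the spectrum to be an interval.
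\end{enumerate}

These statements run against the Bethe--Sommerfeld picture.
Smooth periodic potentials on $\R^d$, $d\geq2$, produce only finitely many
gaps, see Parnovski \cite{par}. On $\Z^2$, Kr\"uger \cite{kr} proved that
small potentials with coprime periods produce none. This was sharpened by
Embree--Fillman \cite{ef} and extended to $\Z^d$ by Han--Jitomirskaya
\cite{hj}. For coprime $p,q$, Theorem~7.1 of \cite{kr} also gives a sequence
$\delta_t>0$ such that the spectrum is an interval whenever
$\|V_t\|_\infty\leq\delta_t$ for all $t$. On $\R^2$, Karpeshina--Lee \cite{kl}
obtain a half-line in the spectrum at the rate $\exp(-2^{\eta t})$ with $\eta$
large enough. Kr\"uger asked how $\delta_t$ behaves, and in his Question~6.4
for a new mechanism that opens gaps, with Cantor spectrum as the goal.
Item (i) is such a mechanism, and by (iii) the sequence $\delta_t$ cannot
be bounded below by a power of the period.

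In dimension one, generic Cantor spectrum goes back to Moser \cite{mo} and
Avron--Simon \cite{as1}, see also Avila \cite{av}. The higher dimensional
examples known to me are of two kinds. Those of
Damanik--Fillman--Gorodetski \cite{dfg} and Helffer--Liu--Qu--Zhou \cite{hlqz}
are sums of one dimensional operators with very thin spectra. Those of
Kachkovskiy--Parnovski--Shterenberg \cite{kps} have monotone quasi-periodic
potentials and small hopping. The examples in \cite{dfg} are limit-periodic,
and the best rate of approximation they allow is left open there.
Here neither separability nor large coupling is available, since the
potential we perturb is arbitrary.

The proof of (i) has two main ingredients. Theorem~\ref{thm:flat} gives one
band a minimum of arbitrarily high order at the given energy. Just below
such a minimum the Green's function is huge on the diagonal, so a tiny
potential on a sparse set of sites scatters the other Bloch waves as if it
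were much larger. Theorem~\ref{thm:maryland} shows that scatterers of this
strength can remove the whole Fermi curve. Its proof is a periodic version of
the solution of the Maryland model by Grempel--Fishman--Prange \cite{gfp},
Figotin--Pastur \cite{fp}, and Simon \cite{si}.

Three further ideas are borrowed. The group computation in
Section~\ref{sec:products} is a variant of the one Goldsheid--Margulis
\cite{gm} made for random operators on a strip. The use of transversality in
Section~\ref{sec:fermi} is in the spirit of Uhlenbeck \cite{uh}.
Reshaping a band by a nearly resonant perturbation of larger period appears
in Parnovski--Shterenberg \cite{ps}, where it removes degeneracies
instead of creating them. For critical points of high order in the physics
literature, see \cite{cb}.

The method is specific to $\Z^2$ and gives no explicit rate beyond all
powers. Questions~\ref{q:rate} and \ref{q:dim} record these two limitations.

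\section{Periodic and limit-periodic potentials}

\subsection{Floquet--Bloch decomposition}

Let $\Delta u(x)=\sum_{|y-x|=1}u(y)$, $H_V=\Delta+V$, and
$e(s)=\E^{2\pi\I s}$. For a sublattice $\Gamma\subseteq\Z^2$ of finite index
$|\Gamma|$, let $\cP(\Gamma)$ be the space of real $\Gamma$-periodic
potentials. Put
$\Gamma^*=\{k\in\R^2: k\cdot\Gamma\subseteq\Z\}$ and
$\T_\Gamma=\R^2/\Gamma^*$. For $k\in\T_\Gamma$ we write $|k|$ for the
distance to $0$, and $\ell^2_{\Gamma,k}$ for the space of functions with
\[
 \psi(x+\gamma)=e(k\cdot\gamma)\psi(x),\qquad\gamma\in\Gamma.
\]
Scalar products here and in $\cP(\Gamma)$ are sums over $\Z^2/\Gamma$.
The restriction of $H_V$ to $\ell^2_{\Gamma,k}$ is denoted by $H_V(k)$.
Passing from $\psi$ to its periodic part $e(-k\cdot x)\psi(x)$ turns $H_V(k)$
into a matrix depending analytically on $k$. We have
$\sigma(H_V)=\bigcup_k\sigma(H_V(k))$, and no band is a single point,
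see \cite[Sections~2 and 3]{kr}. If $\Gamma'\subseteq\Gamma$, then
\begin{equation}\label{eq:fold}
 \ell^2_{\Gamma',k}=\bigoplus_{\xi\in k+\cG}\ell^2_{\Gamma,\xi},
 \qquad \cG=(\Gamma')^*/\Gamma^*.
\end{equation}
By transposition, $\det H_V(-k)=\det H_V(k)$, also for complex $V$.

The energy will be absorbed into the potential, so the object of interest is
\[
 Z_V=\{k\in\T_\Gamma:\ 0\in\sigma(H_V(k))\}=-Z_V.
\]
Near a point where $0$ is a simple eigenvalue, we denote its analytic
continuation by $\lambda_V(k)$ and a normalized analytic eigenfunction by
$\psi_k$. The differential of $\lambda_V(k)$ with respect to $V$ is
\begin{equation}\label{eq:fh}
 d\lambda_V(k)[W]=\langle W,|\psi_k|^2\rangle.
\end{equation}

\begin{definition}
 A point $k\in Z_V$ is regular if $2k\neq0$, the eigenvalue $0$ is simple,
 $\nabla\lambda_V(k)\neq0$, and $\psi_k(x)\neq0$ for all $x\in\Z^2$.
\end{definition}

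This is an open condition on $(V,k)$.

\subsection{The space $\cS$}

We call the lattices $p^s\Z\times q^t\Z$, $s,t\geq0$, {\em admissible}.
From now on {\em periodic} means periodic with respect to an admissible
lattice. For $\alpha\geq0$ define
\[
 \|V\|_\alpha=\|V\|_\infty+\sup_{t\geq0}\,2^{\alpha t}
  \dist_{\ell^\infty}\big(V,\cP(p^t\Z\times q^t\Z)\big).
\]
Then $\cS$ is the Fr\'echet space of real potentials for which all these
norms are finite. Taking best approximations, one sees that it consists of
the potentials \eqref{eq:class} and that periodic potentials are dense in it.
An admissible $\Gamma$ contains $p^t\Z\times q^t\Z$ for some $t$ with
$2^t\leq|\Gamma|$. Hence
\begin{equation}\label{eq:norm}
 \|W\|_\alpha\leq2|\Gamma|^\alpha\|W\|_\infty,\qquad W\in\cP(\Gamma).
\end{equation}

\subsection{Semialgebraic sets}

We use the following standard facts, see \cite{bcr}. Projections and closures
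of semialgebraic sets are semialgebraic and have no larger dimension.
If all fibers of a projection have dimension at most $m$, the dimension of
the set exceeds that of its image by at most $m$. A projection has a
semialgebraic section over its image. A semialgebraic map on a semialgebraic
manifold is $C^1$ on a dense open subset, and a semialgebraic subset
without interior is nowhere dense.

\section{Products of solutions}\label{sec:products}

By \eqref{eq:fh}, the response of an eigenvalue to the potential is a product
of solutions. In this section we show that such products are linearly
independent, except for a set of potentials of large codimension.

Let $\Gamma=a\Z\times b\Z$ and $V\in\cP(\Gamma)$. By a {\em solution space} we
mean a finite dimensional space $X$ of real functions on a strip
$\Z\times\{m,\dots,m+b\}$ that is invariant under translation by $(a,0)$ and
whose elements satisfy $H_Vu(x)=0$ for $m<x_2<m+b$. We regard $\Sym^2X$ as
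the space of homogeneous quadratic polynomials in a basis of $X$. Multiplying
functions pointwise assigns to each such polynomial a function on the strip.

\begin{definition}
 $V$ is $K$-independent if this map is injective on $\Sym^2X$ for every
 solution space $X$ with $\dim X\leq K$.
\end{definition}

Injectivity passes to the complexification. A solution on $\Z^2$ is determined
by two adjacent rows, so we identify it with its restriction to a strip.

\begin{theorem}\label{thm:indep}
 Let $a>K\geq2$. There is $C=C(a,K)$ such that for every $b$, the potentials
 in $\cP(a\Z\times b\Z)$ that are not $K$-independent form a semialgebraic set
 of codimension at least $b/C-C$.
\end{theorem}

Fix $n\leq K$, $T\in\mathrm{GL}_n(\R)$, and a symmetric bilinear form $B$ on
$\R^n$. Let $\mathcal{C}$ be the space of pairs $f,g:\Z\to\R^n$ with
$f_{x+a}=Tf_x$ and $g_{x+a}=Tg_x$. It has dimension $2an$. Put
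$(\Delta_1f)_x=f_{x-1}+f_{x+1}$. For $a$-periodic $v:\Z\to\R$, define
the transfer map
\[
 \tau_v(f,g)=(-(v+\Delta_1)f-g,\ f).
\]
We write $[f_xg_y]$ for the quadratic form $B(f_x,g_y)$ on $\mathcal{C}$, and
similarly $[f_xf_y]$ and so on.

\begin{lemma}\label{lem:block}
 Let $R=(2aK)^2$, and let the values of $(f,g)\in\mathcal{C}$ span $\R^n$.
 Assume that all forms
 \begin{equation}\label{eq:forms}
  [f_xf_x]\circ\tau_{v_j}\circ\dots\circ\tau_{v_1},\qquad
  x\in\Z,\quad 0\leq j\leq R,
 \end{equation}
 vanish at $(f,g)$, for all choices of $v_1,\dots,v_j$. Then $B=0$.
\end{lemma}

\begin{proof}
 Let $\cQ$ be the span of the forms \eqref{eq:forms}. These spans increase
 with the allowed number of factors, and are constant once two consecutive
 ones agree. Their dimension is at most $R$. So $\cQ$ is invariant under all
 $\tau_v$, and hence under the group they generate. This group contains
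 \[
  \tau_0^{-1}\tau_v:(f,g)\mapsto(f,g+vf),\qquad
  \tau_v\tau_0^{-1}:(f,g)\mapsto(f-vg,g).
 \]
 Thus for each residue class modulo $a$, it contains a copy of
 $\mathrm{SL}_2(\R)$ acting on the pairs $(f_x,g_x)$ with $x$ in that class.
 Following $\tau_0$ by the rotation $(f,g)\mapsto(g,-f)$, we see that it
 also contains $\rho(f,g)=(f,g+\Delta_1f)$.

 By the action of $\mathrm{SL}_2(\R)$, if $[f_xf_y]\in\cQ$, then
 \begin{equation}\label{eq:sl2}
  [g_xg_y]\in\cQ,\qquad [f_xg_y]+[g_xf_y]\in\cQ,\qquad
  [f_xg_y]\in\cQ\ \text{ if }x\not\equiv y \pmod a.
 \end{equation}
 We show $[f_xf_y]\in\cQ$ by induction on $y-x\geq0$. Apply $\rho$ to
 $[f_xg_y]+[g_xf_y]$ and discard the terms known to lie in $\cQ$. This gives
 $[f_xf_{y+1}]+[f_{x-1}f_y]\in\cQ$. Since $a\geq3$, the unordered pairs
 $\{x,y+1\}$ and $\{x-1,y\}$ differ modulo $a$. So the diagonal matrices
 in the copies of $\mathrm{SL}_2(\R)$ scale the two terms differently, and both
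 lie in $\cQ$. This completes the induction.

 Next let $x\equiv y$. Applying $\rho$ to $[g_xg_{y+1}]$ and using
 \eqref{eq:sl2} gives $[f_{x+1}g_{y+1}]+[g_xf_y]\in\cQ$, and thus
 $[f_{x+1}g_{y+1}]-[f_xg_y]\in\cQ$.

 At our point $(f,g)$ we therefore have
 \[
  B(f_x,f_y)=B(g_x,g_y)=0,\qquad B(f_x,g_y)=c(y-x),
 \]
 with $c$ supported on $a\Z$. For each $j$, the $a\times a$ matrix
 $(B(f_x,g_{y+ja}))_{0\leq x,y<a}$ is $c(ja)$ times the identity and has rank
 at most $n<a$. Hence $c=0$. As the values of $f$ and $g$ span $\R^n$,
 we get $B=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
 We may fix $m$ modulo $b$ and $n=\dim X$. A basis of $X$ is an
 $\R^n$-valued solution $u$ with $u(x+(a,0))=Tu(x)$, whose values on any two
 adjacent rows span $\R^n$. Injectivity fails if and only if
 $B(u(x),u(x))=0$ on the strip for some symmetric $B\neq0$. By the
 Cayley--Hamilton theorem, these conditions need only be checked at finitely
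 many $x$, so they are semialgebraic.

 Fix $T$, $B$, and the values of $u$ on the first two rows. These data depend
 on at most $2K^2+2aK$ parameters. The interior rows contain
 $\lfloor(b-1)/R\rfloor$ consecutive blocks of $R$ rows. By
 Lemma~\ref{lem:block}, once the potential on the earlier blocks is given, the
 potential on the next block must lie in a proper algebraic subset.
 Hence the codimension is at least $\lfloor(b-1)/R\rfloor-2K^2-2aK$.
\end{proof}

\section{Fermi curves in general position}\label{sec:fermi}

We will have to keep one point of $Z_V$ very degenerate while putting all
others in general position.

\begin{definition}
 A flat family of order $M$ at $k_0\in\T_\Gamma$ is a nonempty set
 \[
  \cM=\{V\in\cO:\ \partial_k^\nu\lambda_V(k_0)=0\text{ for }|\nu|<M\}
 \]
 with the following properties. The set $\cO\subseteq\cP(\Gamma)$ is an open
 ball of $K$-independent potentials with $K\geq M(M+1)+6$. For $V\in\cO$
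 and $k$ near $k_0$, $\lambda_V(k)$ is a simple eigenvalue depending
 analytically on $(V,k)$. The defining equations have independent
 differentials on $\cM$.
\end{definition}

So $\cM$ is a semialgebraic manifold. We put $F_V=Z_V\setminus\{\pm k_0\}$.
We allow $M=0$, meaning that $\cM=\cO$, there is no point $k_0$, and $F_V=Z_V$.

\begin{theorem}\label{thm:regular}
 For a dense set of $V\in\cM$, all points of $F_V$ are regular.
\end{theorem}

For $V\in\cM$, let $X_0$ be the span of the real and imaginary parts of the
functions $\partial_k^\nu\psi_k$ at $k=k_0$, $|\nu|<M$. These solve $H_Vu=0$,
because $\lambda_V$ vanishes to order $M$. The space $X_0$ is
$\Gamma$-invariant and has dimension at most $M(M+1)$. Its complexification is
spanned by generalized eigenfunctions of the translations by $\Gamma$ with
quasimomenta $\pm k_0$. We will repeatedly use that generalized eigenfunctions
with distinct quasimomenta are linearly independent.

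\begin{lemma}\label{lem:conormal}
 Let $X\supseteq X_0$ be a solution space with $\dim X\leq K$. Assume that the
 function assigned to $P\in\Sym^2X$ extends to an element of $\cP(\Gamma)$
 orthogonal to the tangent space $T_V\cM$. Then $P\in\Sym^2X_0$.
\end{lemma}

\begin{proof}
 By \eqref{eq:fh}, the orthogonal complement of $T_V\cM$ is spanned by the
 functions $\partial_k^\nu|\psi_k|^2$ at $k_0$, $|\nu|<M$. By the Leibniz rule
 these come from $\Sym^2X_0$. Now use $K$-independence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
 For $\psi\in\ker H_V(k)$ with periodic part $u$, put
 $v=\langle u,\nabla_kH_V(k)u\rangle$. For a simple eigenvalue and normalized
 $\psi$, this is $\nabla\lambda_V(k)$. A kernel of dimension at least two
 contains a function vanishing at any given site. So if $k\in F_V$ is not
 regular, then there is a normalized $\psi\in\ker H_V(k)$ satisfying one of
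 \[
  \text{(a) } 2k=0,\qquad \text{(b) } v=0,\qquad
  \text{(c) } 2k\neq0\text{ and }\psi(x_0)=0,
 \]
 where $x_0$ belongs to a fixed period cell. Each of these finitely many
 possibilities defines a semialgebraic subset of $\cM$. Assume that one of them
 has interior. Then on an open subset of $\cM$, we can choose $k$ and $\psi$ as
 $C^1$ functions of $V$. Differentiating in a direction $W\in T_V\cM$ gives
 \begin{equation}\label{eq:diff}
  H_V(k)\dot u+Wu+\dot k\cdot\nabla_kH_V(k)u=0.
 \end{equation}
 Pairing with $u$ yields $\langle W,|\psi|^2\rangle=-\dot k\cdot v$.

 In cases (a) and (b) this vanishes. By Lemma~\ref{lem:conormal},
 $(\re\psi)^2+(\im\psi)^2\in\Sym^2X_0$. This forces $\re\psi,\im\psi\in X_0$,
 which is impossible since $k\neq\pm k_0$.

 In case (c), there is $\chi\in\ell^2_{\Gamma,k}\setminus\C\psi$ such that
 $H_V\chi$ is supported on $x_0+\Gamma$. Indeed, if the kernel is larger than
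 $\C\psi$, take $\chi$ in it. Otherwise, the nonzero elements of
 $\ell^2_{\Gamma,k}$ supported on $x_0+\Gamma$ are orthogonal to the kernel and
 so lie in the range. Pair \eqref{eq:diff} with the periodic part of $\chi$.
 The first term drops out because $\dot u(x_0)=0$. Hence the three real
 functionals
 \[
  \langle W,|\psi|^2\rangle,\qquad
  \langle W,\re(\ol\chi\psi)\rangle,\qquad
  \langle W,\im(\ol\chi\psi)\rangle
 \]
 on $T_V\cM$ are linear functions of $\dot k\in\R^2$, and thus are dependent.
 So there are $c\in\C$ and $t\in\R$, not both zero, such that
 $\re(\ol\varphi\psi)$ is orthogonal to $T_V\cM$, where $\varphi=c\chi+t\psi$.

 On the strip whose bottom row contains $x_0$, the space $X_0$ and the real and
 imaginary parts of $\psi$ and $\varphi$ span a solution space. By
 Lemma~\ref{lem:conormal},
 \[
  P=\re\varphi\cdot\re\psi+\im\varphi\cdot\im\psi\in\Sym^2X_0.
 \]
 Since $k\neq-k,\pm k_0$, the functions $\re\psi$ and $\im\psi$ are independent
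 modulo $X_0$. The polynomial $P$ lies in the ideal they generate, so $P=0$.
 Unique factorization gives $\varphi=\I s\psi$ with $s\in\R$ on the strip, and
 hence on $\Z^2$. This implies $c=0$ and then $t=0$, a contradiction.
\end{proof}

The next proposition is a quantitative form of independence. It is important
that the exponent of $d$ does not depend on $M$.

\begin{proposition}\label{prop:three}
 Assume that for all $V\in\cM$ the set $F_V$ consists of regular points and
 avoids a fixed neighborhood of $\pm k_0$. Then the following hold, with $c>0$
 uniform for $V$ in compact subsets of $\cM$.
 \begin{enumerate}
  \item[(i)] If $j\leq3$, $0<d\leq1$, and $\xi_1,\dots,\xi_j\in F_V$ satisfy
   $|\xi_i\pm\xi_l|\geq d$ for $i\neq l$, then
   \[
    \Big\|\sum_{i=1}^j s_i\,d\lambda_V(\xi_i)\big|_{T_V\cM}\Big\|
     \geq c\,d^2|s|,\qquad s\in\R^j.
   \]
  \item[(ii)] If $\xi,\xi'\in F_V$ are distinct, then
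   $\im(\ol{\psi_\xi}\psi_{\xi'})$ does not vanish identically.
 \end{enumerate}
\end{proposition}

\begin{proof}
 The set $F_V$ is a compact smooth curve. On it, let
 $\Phi(\xi)=d\lambda_V(\xi)|_{T_V\cM}=\Phi(-\xi)$, and let superscripts denote
 derivatives with respect to arc length. Take points $\zeta_l\in F_V$, distinct
 up to sign, and multiplicities $m_l$ with $\sum m_l\leq3$. We claim that
 the $\Phi^{(i)}(\zeta_l)$, $i<m_l$, are linearly independent.

 The functions $\psi^{(i)}_{\zeta_l}$ solve $H_Vu=0$, and have polynomial growth
 of degree exactly $i$. Together with their conjugates they are therefore
 independent modulo the complexification of $X_0$, and their span is
 $\Gamma$-invariant. By Lemma~\ref{lem:conormal}, a linear relation among the
 $\Phi^{(i)}(\zeta_l)$ puts the same combination of the polynomials
 $(\psi_{\zeta_l}\ol{\psi_{\zeta_l}})^{(i)}$ in $\Sym^2X_0$. But the monomial
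 $\psi_{\zeta_l}^{(i)}\ol{\psi_{\zeta_l}}$ occurs in just one of them.
 The claim follows.

 To prove (i), it suffices to consider sequences along which $V$ and the
 $\xi_i$ converge. Changing signs, we can assume that any two limits are equal
 or distinct up to sign. In each group of points with a common limit, replace
 the values of $\Phi$ by their successive divided differences. These converge
 to the $\Phi^{(i)}(\zeta_l)/i!$, and so are uniformly independent. The
 matrix producing them from the $\Phi(\xi_i)$ has norm $O(d^{-2})$.
 This gives (i).

 For (ii), the polynomial
 $\ol{\psi_\xi}\psi_{\xi'}-\psi_\xi\ol{\psi_{\xi'}}$ is nonzero, because the
 unordered pairs of quasimomenta $\{-\xi,\xi'\}$ and $\{\xi,-\xi'\}$ differ.
 So (ii) follows from $K$-independence.
\end{proof}

\section{Band minima of high order}

In this section we make many sheets of the Fermi curve cross at one point, and
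then couple them so that their effects on one eigenvalue cancel to high order.

\begin{theorem}\label{thm:flat}
 Let $V_0$ be periodic with $0\in\sigma(H_{V_0})$, let $\cU$ be a neighborhood
 of $V_0$ in $\cS$, and let $M\geq2$ be even. Then there are an admissible
 $\Gamma$ and a flat family $\cM\subseteq\cU\cap\cP(\Gamma)$ of order $M$ at
 some point $k_0$, such that for all $V\in\cM$:
 \begin{enumerate}
  \item[(i)] $c|k-k_0|^M\leq\lambda_V(k)\leq C|k-k_0|^M$ and
   $|\psi_k(x)|\geq c$, for all $x$ and all $k$ in a fixed neighborhood of
   $k_0$, with constants $c,C>0$.
  \item[(ii)] All points of $F_V$ are regular.
 \end{enumerate}
\end{theorem}

Put $n=2(M+1)^2$ and $K=2n+4$. Let $\mathcal{J}$ be the space of polynomials in
$y\in\R^2$ of degree at most $M$. We say that vectors {\em positively span}
$\mathcal{J}$ if every element is a combination of them with strictly positive
coefficients. This is an open condition.

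\begin{lemma}\label{lem:crossing}
 There are an admissible $\Gamma$, a potential $V\in\cP(\Gamma)$ in the
 interior of $\cU$, and $k_0\in\T_\Gamma$ with the following properties.
 \begin{enumerate}
  \item[(i)] In $\cP(\Gamma)$, the potentials that are not $K$-independent have
   codimension greater than $M(M+1)/2$.
  \item[(ii)] $\ker H_V(k_0)$ has an orthonormal basis $\phi_0,\dots,\phi_n$ of
   functions without zeros. In this basis the compression of
   $y\cdot\nabla_kH_V(k_0)$ is $\diag(v_j\cdot y)$, with $v_j\in\R^2$.
  \item[(iii)] Every Hermitian matrix is the compression to this kernel of some
   $W\in\cP(\Gamma)$.
  \item[(iv)] There are real $d_1,\dots,d_n\neq0$ such that the Taylor
   polynomials of the functions $(d_j+v_j\cdot y)^{-1}$, $1\leq j\leq n$,
   positively span $\mathcal{J}$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 By Theorem~\ref{thm:indep}, choose an admissible $\Gamma_0$ with
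 $V_0\in\cP(\Gamma_0)$ such that the $K$-independent potentials contain a dense
 open subset of $\cP(\Gamma_0)$. After adding a small constant to $V_0$, the
 energy $0$ is interior to a band. By Theorem~\ref{thm:regular} with $M=0$,
 there is a ball $\cO\subseteq\cP(\Gamma_0)$ in the interior of $\cU$,
 consisting of $K$-independent potentials for which $Z_V\subseteq\T_{\Gamma_0}$
 is nonempty and has only regular points. All changes of $V$ below take place
 in $\cO$.

 For up to $n+2$ points $\xi_j\in Z_V$ that are distinct up to sign, the
 functions $|\psi_{\xi_j}|^2$ are linearly independent. So by \eqref{eq:fh},
 \begin{equation}\label{eq:submersion}
  V\mapsto(\lambda_V(\xi_j))_j\quad\text{is a submersion.}
 \end{equation}
 In particular, after any small displacement the points lie on $Z_{V'}$ for
 some $V'$ near $V$. If $Z_V$ contains a straight segment, we displace the
 middle one of three points on it. So we can assume that $Z_V$ contains an arc
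 that is not straight, and hence points $\zeta_0,\dots,\zeta_M$ whose gradients
 $\nabla\lambda_V(\zeta_i)$ are pairwise non-parallel.

 For $v\neq0$, the Taylor polynomials of $(l+v\cdot y)^{-1}$, $l=1,\dots,M+1$,
 have the same span as the powers $(v\cdot y)^m$, $0\leq m\leq M$, by the
 Vandermonde determinant. For $M+1$ pairwise non-parallel vectors $v$, these
 powers span $\mathcal{J}$. Since $\nabla\lambda_V$ is odd, the $n$ pairs
 $(d_j,\xi_j)=\pm(l,\zeta_i)$ satisfy (iv) with $v_j=\nabla\lambda_V(\xi_j)$.
 Move the $\xi_j$ slightly along $Z_V$ and add a point $\xi_0\in Z_V$, so that
 $\xi_0,\dots,\xi_n$ are distinct up to sign. After one more displacement,
 $\xi_0$ has an irrational coordinate and
 $\xi_j-\xi_0\in\Z[1/p]\times\Z[1/q]$ for all $j$.

 Choose an admissible $\Gamma\subseteq\Gamma_0$ with $\xi_j-\xi_0\in\Gamma^*$ for
 all $j$. By Theorem~\ref{thm:indep}, we obtain (i) by enlarging its second
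 period. Let $k_0=\xi_0$. The points of $k_0+\Gamma^*/\Gamma_0^*$ are distinct up
 to sign, because $2k_0\notin\Gamma^*$. If one of them other than
 $\xi_0,\dots,\xi_n$ lies on $Z_V$, then by \eqref{eq:submersion} an arbitrarily
 small change of $V$ removes it from $Z_V$ and keeps $\xi_0,\dots,\xi_n$.
 After finitely many such changes, \eqref{eq:fold} gives (ii), with $\phi_j$ a
 multiple of $\psi_{\xi_j}$. Finally, $V$ is $K$-independent as an element of
 $\cP(\Gamma_0)$. So the $\Gamma$-periodic functions $\ol{\phi_j}\phi_l$,
 $0\leq j,l\leq n$, are linearly independent, which is (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
 For $\beta\in(0,\infty)^n$ and a phase $\vartheta\in\R$, let $A(\beta)$ be the
 Hermitian matrix whose nonzero entries are
 \[
  A_{jj}=d_j,\qquad A_{j0}=\ol{A_{0j}}=e(\vartheta)\sqrt{\beta_j},
  \qquad 1\leq j\leq n.
 \]
 Using a linear right inverse in Lemma~\ref{lem:crossing}(iii), choose
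 $W_\beta\in\cP(\Gamma)$ with compression $A(\beta)$. By analytic perturbation
 theory, the eigenvalues near $0$ of $H_{V+\eps W_\beta}(k_0+\eps y)$ are $\eps$
 times those of a Hermitian matrix that is analytic in $(\eps,\beta,y)$ and
 equals $A(\beta)+\diag(v_j\cdot y)$ at $\eps=0$. The Schur complement of the
 latter with respect to the index $0$ is
 \[
  f_\beta(y)=v_0\cdot y-\sum_{j=1}^n\frac{\beta_j}{d_j+v_j\cdot y}.
 \]
 By Lemma~\ref{lem:crossing}(iv), there is $\beta^0$ with
 $f_{\beta^0}(y)=|y|^M+O(|y|^{M+1})$. Then $0$ is a simple eigenvalue of
 $A(\beta^0)$, with eigenvector
 \begin{equation}\label{eq:vector}
  \phi_0-e(\vartheta)\sum_{j=1}^n\frac{\sqrt{\beta^0_j}}{d_j}\,\phi_j.
 \end{equation}
 Since $\phi_0$ has no zeros, we can fix $\vartheta$ so that
 \eqref{eq:vector} has none.

 Let $\mu(\eps,\beta,y)$ be the analytic continuation of this eigenvalue. At
 $\eps=0$, the eigenvalue equation can be written as
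 \[
  f_\beta(y)=\mu\cdot\Big(1+\sum_{j=1}^n
   \frac{\beta_j}{(d_j+v_j\cdot y)(d_j+v_j\cdot y-\mu)}\Big).
 \]
 So near $(\beta^0,0)$, the function $\mu(0,\beta,y)$ is $f_\beta(y)$ times a
 positive analytic function. Consider the map sending $\beta$ to the Taylor
 coefficients of $\mu(0,\beta,\cdot)$ of order less than $M$. It vanishes at
 $\beta^0$, and by Lemma~\ref{lem:crossing}(iv) it is a submersion there.
 For small $\eps>0$, the implicit function theorem gives $\beta(\eps)$ near
 $\beta^0$ at which the same holds for $\mu(\eps,\cdot,\cdot)$. The term of
 order $M$ is still positive for $y\neq0$, and the eigenfunction still has
 no zeros.

 Fix such an $\eps$. Near $V+\eps W_{\beta(\eps)}$, the equations
 $\partial_k^\nu\lambda(k_0)=0$, $|\nu|<M$, have independent differentials and
 define a submanifold of $\cU\cap\cP(\Gamma)$ of codimension $M(M+1)/2$ on which
 (i) holds. By Lemma~\ref{lem:crossing}(i), it is not contained in the closure
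 of the set of potentials that are not $K$-independent. So it contains a flat
 family. By Theorem~\ref{thm:regular}, (ii) holds at some point of this family.
 By (i) and compactness, it then holds in a neighborhood of that point, which we
 take as $\cM$.
\end{proof}

\section{A criterion for opening a gap}

Suppose that a complex potential on one site per period cell removes the Fermi
curve. The next theorem shows that a real potential of larger period then does
the same, at polynomial cost. We write $1_\Gamma$ for the indicator function of
$\Gamma$.

\begin{theorem}\label{thm:maryland}
 Let $\Gamma$ be admissible, $V\in\cP(\Gamma)$, $w\in\C$, and $\Lambda\geq1$.
 Assume that
 \[
  D(k)=\det H_{V+w1_\Gamma}(k)
 \]
 has no zeros on $\T_\Gamma$, and that all derivatives of order six of $\arg D$
 are bounded by $\Lambda$. Then there are an admissible $\Gamma'$ and
 $W\in\cP(\Gamma')$ with
 \[
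  |\Gamma'|\leq C\Lambda^3|\Gamma|,\qquad \|W\|_\infty\leq C\Lambda^3|w|,\qquad
  0\notin\sigma(H_{V+W}).
 \]
 The constant $C$ depends only on $p$ and $q$.
\end{theorem}

Let $\omega\in\T_\Gamma$ have finite order $N$, and let $\theta\in\R$ with
$e(N\theta)\neq1$. Define $W=0$ off $\Gamma$, and
\begin{equation}\label{eq:maryland}
 W(\gamma)=\frac{w-z_\gamma\ol w}{1-z_\gamma},\qquad
 z_\gamma=e(\theta+\omega\cdot\gamma),\qquad\gamma\in\Gamma.
\end{equation}
This potential is real and has the period lattice
$\Gamma_\omega=\{\gamma\in\Gamma:\omega\cdot\gamma\in\Z\}$.

\begin{lemma}\label{lem:maryland}
 The determinant of $H_{V+W}$ on $\ell^2_{\Gamma_\omega,k}$ equals
 \[
  \frac{1}{1-e(N\theta)}\Big(\prod_{j=1}^ND(k+j\omega)
   -e(N\theta)\prod_{j=1}^N\ol{D(k+j\omega)}\Big).
 \]
\end{lemma}

\begin{proof}
 Write $D=P+wQ$, where $P=\det H_V$ and the principal minor $Q$ are real. Let
 $\mathbf{P},\mathbf{Q},\mathbf{D}$ be the diagonal matrices formed by the
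 values at the points $k+j\omega$. By continuity, we can assume that
 $\mathbf{P}$ is invertible. The functions in $\ell^2_{\Gamma_\omega,k}$
 supported on $\Gamma$ have the basis $e((k+j\omega)\cdot x)1_\Gamma(x)$. In
 this basis, the compression of $H_V^{-1}$ is $\mathbf{Q}\mathbf{P}^{-1}$. So
 the determinant in question is
 \[
  \det(\mathbf{P})\det(1+W\mathbf{Q}\mathbf{P}^{-1})
  =\det(\mathbf{P}+W\mathbf{Q}).
 \]
 The operator $\mathbf{Z}$ of multiplication by $z_\gamma$ is $e(\theta)$ times
 the cyclic shift of the basis. By \eqref{eq:maryland},
 $(1-\mathbf{Z})(\mathbf{P}+W\mathbf{Q})=\mathbf{D}-\mathbf{Z}\ol{\mathbf{D}}$.
 Taking determinants gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maryland}]
 Since $D$ is even, its winding numbers vanish. So $\Theta=\arg D$ can be chosen
 as a smooth real function on $\T_\Gamma$. Its Fourier coefficients satisfy
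 $|\widehat\Theta(\gamma)|\leq C\Lambda|\gamma|^{-6}$ for $0\neq\gamma\in\Gamma$.

 Let $\Gamma=a\Z\times b\Z$ and $\ell\geq1$. Choose $i,l$ with
 $\ell\leq p^i<p\ell$ and $p^{2i}\leq q^l<qp^{2i}$, and put
 \[
  \omega=\Big(\frac{1}{ap^i},\frac{1}{bq^l}\Big),\qquad
  \Gamma'=ap^i\Z\times bq^l\Z\subseteq\Gamma_\omega.
 \]
 Then $N\leq p^iq^l\leq C\ell^3$. If $(am_1,bm_2)\in\Gamma_\omega$, then $q^l$
 divides $p^im_2$. So either $|m_2|\geq p^i$, or $m_2=0$ and $p^i$ divides
 $m_1$. Thus all nonzero elements of $\Gamma_\omega$ have length at least
 $\ell$, and
 \[
  \Big|\sum_{j=1}^N\Theta(k+j\omega)-N\widehat\Theta(0)\Big|
  \leq N\sum_{0\neq\gamma\in\Gamma_\omega}|\widehat\Theta(\gamma)|
  \leq\frac{C\Lambda}{\ell}<\frac12,
 \]
 if we take $\ell$ to be a large constant times $\Lambda$. Choose $\theta$ such
 that $e(N\theta)$ has distance at least $1$ from both $1$ and
 $\exp(2\I N\widehat\Theta(0))$. Then the determinant in
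 Lemma~\ref{lem:maryland} is nonzero for all $k$, so
 $0\notin\sigma(H_{V+W})$. Finally
 $|1-z_\gamma|\geq|1-z_\gamma^N|/N\geq1/N$, and hence $\|W\|_\infty\leq2N|w|$.
\end{proof}

\section{Opening a gap at a given energy}

We can now state the central result.

\begin{theorem}\label{thm:gap}
 Let $V_0$ be periodic, $E\in\R$, $\alpha\geq0$, and $\eps>0$. Then there is a
 periodic $W$ with $\|W\|_\alpha<\eps$ and $E\notin\sigma(\Delta+V_0+W)$.
\end{theorem}

It will follow from the next proposition. The point is that the size of the
perturbation improves with $M$, while the exponent $C_0$ does not depend on $M$.

\begin{proposition}\label{prop:sparse}
 There is an absolute constant $C_0$ with the following property. Let $\cM$ be
 as in Theorem~\ref{thm:flat}, with $M\geq500$. For all large $L$, there are
 $V\in\cM$, an admissible $\Gamma_L\subseteq\Gamma$, $U\in\cP(\Gamma_L)$, and
 $w\in\C$ with
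 \[
  |\Gamma_L|\leq CL^2,\qquad\|U\|_\infty+|w|\leq CL^{1-M/2},
 \]
 such that $(\Gamma_L,V+U,w)$ satisfies the assumptions of
 Theorem~\ref{thm:maryland} with $\Lambda=CL^{C_0}$.
\end{proposition}

Here and in the rest of the section, constants $c,C>0$ may depend on $\cM$ but
not on $L$. We let $V$ range over a small closed cube in a coordinate chart of
$\cM$. Then there is an open set $\Omega\subseteq\T_\Gamma$, away from
$\pm k_0$, that contains a $c$-neighborhood of every $F_V$ and on which
\[
 c\dist(\xi,F_V)\leq|\lambda_V(\xi)|\leq C\dist(\xi,F_V),\qquad
 |\psi_\xi(x)|\geq c.
\]
All eigenvalues of $H_V(\xi)$ are bounded away from $0$, except for
$\lambda_V(\xi)$ with $\xi$ in $\Omega$ or near $\pm k_0$. On $\Omega$ we fix
the phase by $\psi_\xi(0)>0$. We call $\xi$ {\em $\eta$-resonant} if
$\xi\in\Omega$ and $|\lambda_V(\xi)|\leq\eta$.

\subsection{Avoiding resonances}

Let $\Gamma=a\Z\times b\Z$. Put $\Gamma_L=ap^i\Z\times bq^j\Z$, where
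$L\leq p^i<pL$ and $L\leq q^j<qL$. The group $\cG=\Gamma_L^*/\Gamma^*$ has
$N\leq CL^2$ elements, and they are $c/L$-separated.

With $s=\lfloor L/10\rfloor$, let $Y\subseteq\Z^2$ consist of the points
\begin{equation}\label{eq:sites}
 0,\quad(as,0),\quad(a(2s+1),0),\quad(0,bs),\quad(0,b(2s+1)),
\end{equation}
and of one further point from each class in $\Z^2/\Gamma$. We choose these
further points such that $|y|\leq CL$ and the points $y+\gamma$, with $y\in Y$
and $\gamma\in\Gamma_L$, are $cL$-separated. The number of elements of $Y$ does
not depend on $L$. We claim that if $\xi$ and $\xi'=\xi+Q$ are $c$-resonant and
$0\neq Q\in\cG$, then
\begin{equation}\label{eq:nonreal}
 \max_{y\in Y}\big|\im\big(\ol{\psi_\xi(y)}\psi_{\xi'}(y)\big)\big|\geq c/L.
\end{equation}
Translating $y$ by $\gamma\in\Gamma$ multiplies the product by
$e(Q\cdot\gamma)$. Suppose first that $2Q\neq0$. The points \eqref{eq:sites}
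generate $\Gamma$, so $2Q\cdot y\notin\Z$ for one of them. Since $Q\cdot y$ is
rational with denominator at most $CL$, we get $|\sin(2\pi Q\cdot y)|\geq c/L$
and hence \eqref{eq:nonreal}. If $2Q=0$, then $e(Q\cdot\gamma)=\pm1$, so the
maximum over $Y$ is the maximum over $\Z^2$. There are only three such $Q$ in
$\T_\Gamma$, and \eqref{eq:nonreal} follows from
Proposition~\ref{prop:three}(ii) and compactness.

For $t\in[1,2]^{Y\setminus\{0\}}$, define
\[
 B(\xi,\xi')=\sum_{y\in Y\setminus\{0\}}t_y\,\ol{\psi_\xi(y)}\psi_{\xi'}(y).
\]

\begin{lemma}\label{lem:nonres}
 Let $\eta=L^{-50}$. For large $L$, there are $V$ and $t$ such that every coset
 $k+\cG$ contains at most two $\eta$-resonant points, and
 $|\im B(\xi,\xi')|\geq\eta$ whenever it contains two such points
 $\xi\neq\xi'$.
\end{lemma}

\begin{proof}
 The set $\mathcal{T}=\{\xi\in\T_\Gamma:2\xi\in\cG\}$ has $4N$ elements. By
 Proposition~\ref{prop:three}(i) with $j=1$, each of them is $L^{-3}$-resonant
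 for a set of $V$ of measure at most $CL^{-3}$. So there is $V_1$ in the middle
 half of our cube for which none of them is. Choose $V$ uniformly at random in
 the cube of side $L^{-7}$ centered at $V_1$, and choose $t$ uniformly and
 independently.

 Fix $j\in\{2,3\}$ distinct points $\xi_1,\dots,\xi_j$ of one coset. Suppose
 they are all $C\eta$-resonant for some $V$ in the small cube. Then they lie
 within $CL^{-7}$ of $F_{V_1}$, and hence at distance at least $cL^{-3}$ from
 $\mathcal{T}$. As $\xi_i+\xi_l\in2\xi_i+\cG$, this gives
 $|\xi_i\pm\xi_l|\geq cL^{-3}$ for $i\neq l$. Apply
 Proposition~\ref{prop:three}(i) to the nearest points of $F_{V_1}$. It shows
 that on the small cube, the differential of $V\mapsto(\lambda_V(\xi_i))_i$ is
 within $CL^{-7}$ of a fixed linear map whose $j$ singular values are at least
 $cL^{-6}$. So along all translates of a suitable $j$-dimensional subspace, the
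 map shrinks distances at most by a factor $cL^{-6}$. By Fubini's theorem, the
 probability that all $j$ points are $C\eta$-resonant is at most
 $C(\eta L^{13})^j$. For $j=2$ and such a $V$, the probability in $t$ that also
 $|\im B(\xi_1,\xi_2)|\leq C\eta$ is at most $C\eta L$, by \eqref{eq:nonreal}.

 For fixed $Q\in\cG$, the functions $\lambda_V(\xi+Q)$ and $B(\xi,\xi+Q)$ are
 Lipschitz in $\xi$, uniformly in $L$. So if the conclusion fails, one of these
 events occurs with $\xi_1$ in a fixed $\eta$-net of $C\eta^{-2}$ points. The
 probability of this is at most
 \[
  C\eta^{-2}\big(N^2(\eta L^{13})^3+N(\eta L^{13})^2\eta L\big)
  \leq C\eta L^{43}<1.\qedhere
 \]
\end{proof}

\subsection{The Green's function}

Fix $V$ and $t$ as in Lemma~\ref{lem:nonres}, and put
\[
 r=L^{-1/2},\qquad\kappa=r^M\leq\eta/2.
\]
Adding the constant $\kappa$ to $V$ moves the energy $0$ just below the flat
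minimum. Let $R(k)$ be the compression to the sites $Y$ of the inverse of
$H_{V+\kappa}$ on $\ell^2_{\Gamma_L,k}$. By \eqref{eq:fold},
\begin{equation}\label{eq:green}
 R(k)_{yy'}=\frac1N\sum_{\xi\in k+\cG}\sum_m
  \frac{\psi_{m,\xi}(y)\ol{\psi_{m,\xi}(y')}}{E_m(\xi)+\kappa},
\end{equation}
where $E_m(\xi)$ and $\psi_{m,\xi}$ are the eigenvalues and orthonormal
eigenfunctions of $H_V$ on $\ell^2_{\Gamma,\xi}$.

Fix $k_*$. Let $\Xi$ be the set of $\eta$-resonant points of $k_*+\cG$, and let
these points move with $k$ near $k_*$. Define the matrices
\[
 \Psi=(\psi_\xi(y))_{y\in Y,\,\xi\in\Xi},\qquad
 \mathbf{E}=\diag(\lambda_V(\xi)+\kappa)_{\xi\in\Xi}.
\]

\begin{lemma}\label{lem:green}
 There is a diagonal matrix $g=\diag(g_y)$, independent of $k$ and $k_*$, with
 $g_y\geq cL^{M/2-1}$, such that near $k_*$
 \[
  R(k)=g+S(k)+\frac1N\Psi\mathbf{E}^{-1}\Psi^*,\qquad
  \|\partial^\nu S(k_*)\|\leq C\eta^{-1-|\nu|}\quad\text{for }|\nu|\leq6.
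 \]
\end{lemma}

\begin{proof}
 Let $0\leq\chi\leq1$ be a smooth function, equal to $1$ near $\pm k_0$ and
 supported in small fixed neighborhoods of these points. Separate from the inner
 sum in \eqref{eq:green} the term
 \[
  h_{yy'}(\xi)=\chi(\xi)\frac{\psi_\xi(y)\ol{\psi_\xi(y')}}{\lambda_V(\xi)+\kappa}.
 \]
 By Theorem~\ref{thm:flat}(i), on the support of $\chi$ we have
 $|\partial^\nu\lambda_V|\leq C_\nu(\lambda_V+\kappa)r^{-|\nu|}$ for all $\nu$.
 So $h_{yy'}(\xi)$ is $e(\xi\cdot(y-y'))$ times a function whose derivatives of
 order $m$ are $O(\kappa^{-1}r^{-m})$. Its Fourier coefficients thus satisfy
 \[
  |\widehat h_{yy'}(\gamma)|\leq C_m\kappa^{-1}(r|y-y'-\gamma|)^{-m}
 \]
 for every $m$. Averaging over $k+\cG$ keeps only those with
 $\gamma\in\Gamma_L$. Unless $y=y'$ and $\gamma=0$, we have
 $|y-y'-\gamma|\geq cL$ and so $r|y-y'-\gamma|\geq c|y-y'-\gamma|^{1/2}$. Taking
 $m$ large, we see that these coefficients contribute a function that is
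 bounded together with six derivatives. The remaining coefficient
 $g_y=\widehat h_{yy}(0)$ is the mean of $h_{yy}\geq0$. Integrating over
 $|\xi-k_0|\leq r$ gives $g_y\geq cr^2/\kappa=cL^{M/2-1}$.

 In what is left of \eqref{eq:green} after removing $h$ and the terms from
 $\Xi$, all denominators have modulus at least $\eta/2$ at $k_*$. Each
 derivative costs a factor $C\eta^{-1}$, which also covers the factor $CL$
 coming from $e(\xi\cdot(y-y'))$.
\end{proof}

\subsection{The sparse perturbation}

Set $t_0=\I$, $\mathbf{t}=\diag(t_y)_{y\in Y}$, and $\mu=\eta^4$. Define
\begin{equation}\label{eq:ports}
 w_y=\frac{\mu t_y}{1-\mu t_yg_y},\qquad
 U=\kappa+\sum_{y\in Y\setminus\{0\}}w_y1_{y+\Gamma_L},\qquad w=w_0.
\end{equation}
The potential $U$ is real. Since $M\geq500$, we have $\mu g_y\geq2$ for large
$L$. Hence $|w_y|\leq2/g_y\leq CL^{1-M/2}$. These values are much smaller than
$\mu$, but we will see that they act on the Fermi curve with strength
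$\mu t_y$. To handle the points where two sheets cross, we need

\begin{lemma}\label{lem:two}
 Let $B$ be a Hermitian $2\times2$ matrix with $\|B\|\leq C$ and
 $|\im B_{12}|\geq\eta$, and let $z\in[c,C]^2$. Then there is $C'=C'(c,C)$ such
 that for every real diagonal matrix $A$,
 \[
  \|(A+B+\I zz^{\mathsf T})^{-1}\|\leq C'\eta^{-2}.
 \]
\end{lemma}

\begin{proof}
 Let $\zeta=z_1z_2$ and $X=\diag(1+s,1-s)$, where
 $s=-\zeta\im B_{12}/(\zeta^2+|B_{12}|^2)$. Then $|s|\leq1/2$. The imaginary
 part of the operator $X(A+B+\I zz^{\mathsf T})$ is
 \[
  \begin{pmatrix}(1+s)z_1^2&\zeta-\I sB_{12}\\
  \zeta+\I s\ol{B_{12}}&(1-s)z_2^2\end{pmatrix}.
 \]
 Its trace is positive and bounded, and its determinant is
 \[
  -2s\zeta\im B_{12}-s^2(\zeta^2+|B_{12}|^2)
  =\frac{\zeta^2(\im B_{12})^2}{\zeta^2+|B_{12}|^2}.
 \]
 So it is bounded below by a constant times $\eta^2$, which gives the bound on
 the inverse.
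\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
 It remains to study the determinant $D(k)$ of $H_{V+U+w1_{\Gamma_L}}$ on
 $\ell^2_{\Gamma_L,k}$. With $\mathbf{w}=\diag(w_y)$, we have
 $D=\det(H_{V+\kappa})\det(1+\mathbf{w}R)$, and by \eqref{eq:ports}
 \[
  1+\mathbf{w}R=(1-\mu\mathbf{t}g)^{-1}\big(1+\mu\mathbf{t}(R-g)\big).
 \]
 Insert Lemma~\ref{lem:green} and use $\det(1+AA')=\det(1+A'A)$. Near $k_*$, we
 obtain
 \begin{equation}\label{eq:D}
 \begin{split}
  D(k)&=\mathrm{const}\cdot D_0(k)\,\det(1+\mu\mathbf{t}S(k))\,\det J(k),\\
  J&=\frac N\mu\mathbf{E}+\Psi^*(1+\mu\mathbf{t}S)^{-1}\mathbf{t}\Psi.
 \end{split}
 \end{equation}
 Here the constant is nonzero, and $D_0$ is the product of the eigenvalues of
 $H_{V+\kappa}$ other than the entries of $\mathbf{E}$. So $D_0$ is real and
 nonzero near $k_*$. The identity holds where $\mathbf{E}$ is invertible, and
 then near $k_*$ by continuity.

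 At $k_*$ we have $\|\mu\mathbf{t}S\|\leq C\eta^3$. Therefore
 \[
  J(k_*)=\frac N\mu\mathbf{E}+\big(B(\xi,\xi')\big)_{\xi,\xi'\in\Xi}
   +\I zz^{\mathsf T}+O(\eta^3),\qquad z=(\psi_\xi(0))_{\xi\in\Xi}.
 \]
 If $\Xi$ is empty, the factor $\det J$ is absent. If $\Xi$ has one element,
 then $\im J(k_*)\geq c$. Otherwise Lemmas~\ref{lem:nonres} and \ref{lem:two}
 apply. In both of the latter cases $\|J(k_*)^{-1}\|\leq C\eta^{-2}$.
 Hence $D(k_*)\neq0$.

 By \eqref{eq:D}, the derivatives of $\arg D$ are those of
 $\im\log\det(1+\mu\mathbf{t}S)+\im\log\det J$. A derivative of order six of
 $\log\det J$ is a sum of traces of products of at most six factors
 $J^{-1}\partial^\nu J$, and likewise for $1+\mu\mathbf{t}S$. The matrices have
 bounded size, and at $k_*$ each factor is bounded by $C$ times a fixed
 polynomial in $L$, $\eta^{-1}$, and $\mu^{-1}$. Since $\eta=L^{-50}$,
 $\mu=L^{-200}$, and $k_*$ was arbitrary, we obtain the bound $CL^{C_0}$ with
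 $C_0$ absolute.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
 We can assume $E=0\in\sigma(H_{V_0})$. Choose an even $M\geq500$ with
 $M>2(3C_0+2)(1+\alpha)$. Apply Theorem~\ref{thm:flat} with
 $\cU=\{V:\|V-V_0\|_\alpha<\eps/2\}$, then Proposition~\ref{prop:sparse}, and
 then Theorem~\ref{thm:maryland}. We obtain $V\in\cM$ and a potential $W'$,
 which includes $U$, such that $0\notin\sigma(H_{V+W'})$. It has an admissible
 period lattice of index at most $CL^{3C_0+2}$ and satisfies
 $\|W'\|_\infty\leq CL^{3C_0+1-M/2}$. By \eqref{eq:norm},
 \[
  \|W'\|_\alpha\leq CL^{(3C_0+2)(1+\alpha)-M/2}<\eps/2
 \]
 for large $L$. Take $W=V-V_0+W'$.
\end{proof}

\section{Generic limit-periodic potentials}

Let $\cN_V(E)$ be the integrated density of states of $\Delta+V$. For almost
periodic $V$ on $\Z^2$, it is continuous in $E$ by Craig--Simon \cite{cs}, and
the support of the measure $d\cN_V$ is the spectrum, see \cite{as2}. In
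particular, the spectrum has no isolated points. Furthermore $\cN_{V+W}(E)$ lies
between the two values $\cN_V(E\pm\|W\|_\infty)$, so $\cN_V(E)$ is also
continuous in $V$.

\begin{theorem}\label{thm:cantor}
 For every $V$ in a dense $G_\delta$ subset of $\cS$:
 \begin{enumerate}
  \item[(i)] $\sigma(\Delta+V)$ is a Cantor set.
  \item[(ii)] $\cN_V$ is not H\"older continuous, with any exponent, on any open
   interval that meets $\sigma(\Delta+V)$.
 \end{enumerate}
\end{theorem}

\begin{proof}
 For each rational $E$, the set $\{V\in\cS:E\notin\sigma(H_V)\}$ is open. It is
 dense by Theorem~\ref{thm:gap}, because the norms $\|\cdot\|_\alpha$ increase
 with $\alpha$ and periodic potentials are dense. For $V$ in all these sets, the
 spectrum is compact, has no interior, and has no isolated points.

 For (ii), let $I$ be an open interval with rational endpoints and length at most
 one, and let $n\geq1$. Consider the set of $V$ such that either
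 $\sigma(H_V)\cap\ol I=\emptyset$, or
 \[
  \cN_V(E')-\cN_V(E)>n(E'-E)^{1/n}\quad\text{for some }E<E'\text{ in }I.
 \]
 This set is open. To see that it is dense, let $V_0$ be periodic with spectrum
 meeting $\ol I$. After adding a small constant, there is
 $E\in I\cap\sigma(H_{V_0})$. Theorem~\ref{thm:flat}, applied to $V_0-E$ with
 $M>2n$, gives periodic potentials $V$ arbitrarily close to $V_0$ with
 \begin{equation}\label{eq:vanhove}
  \cN_V(E+h)-\cN_V(E)\geq ch^{2/M}
 \end{equation}
 for all small $h>0$. These belong to the set. A potential that lies in these
 sets for all $I$ and $n$ satisfies (ii), and Baire's theorem finishes the proof.
\end{proof}

The same proof applies in the closure of the periodic potentials with respect to
any single norm $\|\cdot\|_\alpha$. We also note a consequence of
\eqref{eq:vanhove} and H\"older's inequality. For every $s>1$, there are
arbitrarily small periodic potentials on $\Z^2$ whose density of states is not
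in $L^s$. So the bound asked for in Question~4.5 of \cite{kr} fails even for
individual potentials.

Finally, we turn to the sequence $\delta_t$.

\begin{corollary}\label{cor:rate}
 Let $E\in(-4,4)$, $A>1$, and $\eps>0$. There are $(p^t,q^t)$-periodic
 potentials $V_t$ with $\|V_t\|_\infty\leq\eps A^{-t}$, all but finitely many of
 them zero, such that $E$ lies in a bounded gap of
 $\sigma(\Delta+\sum_tV_t)$. Hence, if $\delta_t>0$ is a summable sequence such
 that $\|V_t\|_\infty\leq\delta_t$ for all $t$ forces the spectrum to be an
 interval, then $\liminf_{t\to\infty}\delta_t^{1/t}=0$.
\end{corollary}

\begin{proof}
 Let $2^\alpha=A$. Theorem~\ref{thm:gap} with $V_0=0$ gives a periodic $W$ with
 $E\notin\sigma(H_W)$ and $\|W\|_\alpha<\min(\eps/(2A),4-|E|)$. Since
 $\sigma(\Delta)=[-4,4]$, there is spectrum on both sides of $E$. Let $W_t$ be a
 best $(p^t,q^t)$-periodic approximation of $W$. Put $V_1=W_1$ and
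 $V_t=W_t-W_{t-1}$ for $t\geq2$. Then $\sum_tV_t=W$ and
 $\|V_t\|_\infty\leq2A^{1-t}\|W\|_\alpha\leq\eps A^{-t}$.
\end{proof}

There is a wide range between the rates excluded here and the rate of
Karpeshina and Lee. Narrowing it from our side would require control of the
period and of the constants in Theorem~\ref{thm:flat} as $M\to\infty$.

\begin{question}\label{q:rate}
 For coprime $p,q$, can one take $\delta_t=\eps\exp(-t^{s})$ for some $s>1$
 and $\eps>0$?
\end{question}

Dimension two was used in an essential way. The existence of a Bloch wave of
energy $0$ that vanishes at a given site imposes three real conditions, while the
quasimomentum supplies only two parameters. For $d\geq3$, one therefore cannot
expect the determinant in Theorem~\ref{thm:maryland} to be free of zeros.

\begin{question}\label{q:dim}
 Does Theorem~\ref{thm:cantor} hold on $\Z^d$ for $d\geq3$?
\end{question}

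\end{document}
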